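\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{{\mathbb F_n}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\dS}{d_{\mathcal S}}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\St}{St}

\begin{document}

\title[Quasi-geodesics in $\Out(\F)$ without back-tracking]
{Quasi-geodesics in $\Out(\F)$ that do not back-track in the free splitting graph}
\author{Claude}
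\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that any two points of $\Out(\F)$, $n\ge3$, are joined by a uniform quasi-geodesic whose shadows in the free splitting graph and the free factor graph of $\F$ are reparametrized quasi-geodesics. This answers a question of Qing and Rafi. In contrast, for every proper free factor of rank at least two, there are pairs of points between which all quasi-geodesics back-track in that factor by a definite fraction of the distance. The main tool is an estimate for the word length of an automorphism in terms of the word lengths of inner automorphisms.
\end{abstract}

\maketitle

\section{Introduction}

Let $\F$ be the free group with basis $s_1,\dots,s_n$. We write $\|\cdot\|$ for word length in $\Aut(\F)$ and in $\Out(\F)$ with respect to the Nielsen generators. For each free factor $\cA$ of rank at least two, including $\cA=\F$, there are coarsely Lipschitz \emph{shadow maps}
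\[
\Out(\F)\to\cS(\cA)\to\cF(\cA)
\]
to the free splitting graph and the free factor graph of $\cA$. We denote their composition by $\Theta_\cA$. Both graphs are hyperbolic \cite{HM1,BF1}.

These maps imitate subsurface projections. In the mapping class group, the hierarchy paths of Masur and Minsky \cite{MM} are quasi-geodesics whose shadows in all curve graphs are reparametrized quasi-geodesics. Qing and Rafi \cite{QR} proved that $\Out(\F)$ has no such paths. Working with a rank two factor $\cA<\mathbb F_3$, they found pairs of points between which every quasi-geodesic of a given quality back-tracks in $\cF(\cA)$ by more than any prescribed amount.

They also asked whether back-tracking can always be avoided in $\cS(\F)$ itself. This was known at two extremes. Stabilizers of free splittings are undistorted \cite{HM2}, and surgery paths whose shadows in $\cS(\F)$ are \emph{parametrized} quasi-geodesics are quasi-geodesics in $\Out(\F)$ \cite{HH}. In general, however, neither folding paths nor surgery paths are quasi-geodesics \cite{QR,HH}. We show that the answer is yes, with uniform constants.

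\begin{introthm}[No back-tracking in the whole group]\label{A}
For every $n\ge3$ there are $K$ and $C$ such that each $\phi\in\Out(\F)$ is joined to the identity by a $(K,C)$--quasi-geodesic whose shadows in $\cS(\F)$ and $\cF(\F)$ are reparametrized $(K,C)$--quasi-geodesics.
\end{introthm}

We also extend the back-tracking theorem of \cite{QR} to every proper factor and obtain the optimal rate.

\begin{introthm}[Linear back-tracking in sub-factors]\label{B}
Let $\cA<\F$ be a proper free factor of rank at least two. There are a constant $C$ and elements $\phi_q\in\Out(\F)$, $q\ge1$, with $\|\phi_q\|\le Cq$ and $\Theta_\cA(\phi_q)=\Theta_\cA(\mathrm{id})$, such that every edge path $p$ of length $m$ from $\mathrm{id}$ to $\phi_q$ satisfies
\[
\max_i\, d_{\cF(\cA)}\big(\Theta_\cA(\mathrm{id}),\Theta_\cA(p(i))\big)\ \ge\ \frac qC-C\log(2m).
\]
\end{introthm}

Thus, for large $q$, the shadow of a quasi-geodesic of given quality from $\mathrm{id}$ to $\phi_q$ is a loop of diameter at least a fixed multiple of $\|\phi_q\|$. This is best possible because $\Theta_\cA$ is coarsely Lipschitz. Moreover, a path from $\mathrm{id}$ to $\phi_q$ whose shadow stays bounded has exponential length. Both statements hold in $\cS(\cA)$ as well. Together the two theorems say that uniform quasi-geodesics without back-tracking in $\cS(\cA)$, or in $\cF(\cA)$, exist if and only if $\cA=\F$.

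The main step towards Theorem~\ref{A} is an estimate for word length. For $g\in\F$, let $\|g\|$ be the word length in $\Aut(\F)$ of conjugation by $g$. This can be exponentially smaller than the length of $g$ in $\F$.

\begin{introthm}\label{C}
For every $n\ge2$ there is $C$ such that, for all $\Phi\in\Aut(\F)$,
\[
\frac1C\max_i\|\Phi(s_i)\|-C\ \le\ \|\Phi\|\ \le\ C\max_i\|\Phi(s_i)\|+C .
\]
\end{introthm}

The first inequality is immediate. We prove the second in Section~\ref{Sec:length}, by induction on the rank. The induction also shows that an element which moves a base point of $\cS(\F)$ a bounded distance is an efficient product of boundedly many elements of stabilizers of splittings. In Section~\ref{Sec:quasi} we combine such products along a geodesic of $\cS(\F)$, and we insert Dehn twists that keep the parts of the resulting path away from one another. Theorem~\ref{B} is proved in Section~\ref{Sec:sub}.

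Several ideas come from earlier work. The surgery of Section~\ref{Sec:surgery} is a tree version of Hatcher's sphere surgery \cite{Ha,HiHo}, set up in the manner of the geometric trees of \cite{LP}. Two-coloured fold sequences come from \cite{HM1}, and Lemma~\ref{merge} is modelled on the contraction arguments of \cite{HM1,HiHo}. Boundary points are used to choose base points in a Lipschitz way in \cite{Mo,HM2}. Our twist coordinate is a variant of those in \cite{Al,CP,QR}. Automorphisms like $\phi_q$ appear in \cite{BV,HM2,QR}.

\section{Background}

Throughout, $n\ge2$. We write $a\prec b$ if $a\le Cb+C$ with $C$ depending only on $n$. Subscripts record any further dependence. A sequence is a \emph{reparametrized quasi-geodesic} if it can be cut into consecutive pieces of bounded diameter whose initial points form a quasi-geodesic.

\subsection{Splittings and spheres}

A \emph{splitting} is a minimal simplicial action of $\F$, with trivial edge stabilizers, on a tree that is not a point. We allow subdivisions. Vertices of valence at least three are \emph{natural}, and they cut the tree into \emph{natural edges}. There are at most $2n-2$ orbits of natural vertices and at most $3n-3$ orbits of natural edges. The interior of a natural edge is disjoint from its translates. Maps between trees are continuous and equivariant, and simplicial maps send edges onto edges.

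A \emph{sphere} is a splitting with one orbit of natural edges. It is \emph{non-separating} if its quotient graph is a loop. Each edge of a splitting $X$ determines a \emph{sphere of $X$}, by collapsing the other orbits. It also determines a partition of $\partial\F$ into two clopen \emph{half-spaces}, which is unchanged by collapsing other edges. The partition determines the sphere, and distinct natural edges give distinct partitions. Two spheres are \emph{compatible} if they are spheres of a common splitting.

The graph $\cS=\cS(\F)$ has splittings as vertices and collapses as edges. Its metric is $\dS$. Let $\cK\subset\cS$ be the subgraph spanned by the free actions, with its own path metric $d$. This is the $1$--skeleton of the spine of Outer Space, and $\Out(\F)$ acts on it properly and cocompactly \cite{CV}. Every splitting is a collapse of a tree in $\cK$. A \emph{rose} is the Cayley tree of a basis, and every tree in $\cK$ collapses to a rose. Let $R_0$ be the rose of $s_1,\dots,s_n$. The shadow of $\phi$ in $\cS(\cA)$ is the minimal $\cA$--subtree $(\phi R_0)|\cA$. For a sphere $X$, let $\St(X)\subset\cK$ be spanned by the trees that have $X$ as a sphere.

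A \emph{fold path} is a sequence of folds $X_0\to\dots\to X_N$ such that, at each vertex of each $X_i$, at least two edges have different images in $X_N$. We use the following known results.

\begin{theorem}\label{known}\leavevmode
\begin{enumerate}[(i)]
\item The graph $\cS$ is hyperbolic, and fold paths are uniform reparametrized quasi-geodesics (\cite{HM1}; see \cite[Theorem A.12]{BF2} or \cite[Theorem 5.4]{HM3} for this form).
\item The projection $\pi\colon\cS(\F)\to\cF(\F)$ is coarsely Lipschitz and coarsely equivariant, and it sends quasi-geodesics uniformly to reparametrized quasi-geodesics \cite{KR}. Fully irreducible elements act loxodromically on $\cF(\F)$ \cite{BF1}. For $n=2$, $\cF(\F)$ is the Farey graph and $\pi$ is a quasi-isometry.
\item Stabilizers of splittings are undistorted in $\Out(\F)$. For a sphere $X$, the graph $\St(X)$ is connected, is cocompact under the stabilizer of $X$, and is quasi-isometrically embedded in $\cK$. A non-separating sphere is determined by its vertex group \cite{HM2}.
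\end{enumerate}
\end{theorem}

The constants in (iii) are uniform because there are finitely many orbits of splittings.

\subsection{Pointed trees}

Let $\cK^\bullet$ be the graph whose vertices are pairs $(T,p)$, where $T\in\cK$ and $p$ is a natural vertex or an open natural edge of $T$. We join $(T,p)$ to $(T,p')$ if the two cells are incident, and we join $(T,p)$ to its image under each collapse in $\cK$. A point of $T$ stands for the cell containing it. With this convention, a collapse between subdivided trees in $\cK$ moves a pointed tree by at most $2$.

The \emph{cost} $c_T(p,q)$ is the distance in $\cK^\bullet$ from $(T,p)$ to $(T,q)$. It is an $\F$--invariant pseudo-metric on $T$. The \emph{cost of a map} $f\colon U\to T$ between trees in $\cK$ is the supremum of $c_T(f(p),f(q))$ over points $p,q$ in a common natural edge of $U$. Let $\Lambda(U,T)$ be the least cost of such a map.

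The group $\Aut(\F)$ acts properly and cocompactly on the connected graph $\cK^\bullet$. Hence $\|g\|$ is comparable to $c_{R_0}(1,g)$.

Let $\omega$ be a triple of distinct points of $\partial\F$. For $T\in\cK$, let $\omega_T$ be its median. For a collapse $X$ of $T$, let $\omega_X$ be the image of $\omega_T$. This does not depend on $T$, since $\omega_X$ lies on the side of each edge that contains at least two points of $\omega$. In particular,
\begin{equation}\label{section}
T\mapsto(T,\omega_T)\quad\text{is a $1$--Lipschitz map }\cK\to\cK^\bullet .
\end{equation}

\begin{lemma}\label{cost}
Let $U,U',T,T'\in\cK$.
\begin{enumerate}[(i)]
\item If $p',q'\in[p,q]\subset T$, then $c_T(p',q')\prec c_T(p,q)$. In particular, $\|g'\|\prec\|g\|$ for every subword $g'$ of a reduced word $g$.
\item $\Lambda(U,T')\prec\Lambda(U,T)+d(T,T')$, and hence $\Lambda(U,T)\prec d(U,T)$. If $d(U,U')\le1$, then $\Lambda(U',T)\prec\Lambda(U,T)$.
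\item If $f\colon U\to T$ is injective on a segment $[p,q]$ whose translates cover $U$, then $f$ has cost $\prec c_T(f(p),f(q))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Extend $[p,q]$ to a line, oriented from $p$ to $q$, with ends $\eta^\pm$. Nearest point projection to the line with these ends commutes with collapses. So there is a geodesic of $\cK^\bullet$ from $(T,p)$ to $(T,q)$ whose base points all lie on this line. We may assume that $p'$ is natural, so that $p'=\omega_T$ for some $\omega=(\eta^-,\eta^+,\xi)$. The base point starts weakly before the median of $\omega$ and ends weakly after it. A single step cannot take it from strictly before to strictly after, so at some time it equals the median. Returning to $T$ by \eqref{section} gives $c_T(p,p')\le2c_T(p,q)$. The same holds for $q'$.

(ii) Given $f\colon U\to T$, choose equivariantly, for each natural vertex $x$ of $U$, a triple $\omega(x)$ whose median in $T$ shares a natural edge with $f(x)$. Map $x$ to $\omega(x)_{T'}$, map natural edges to segments, and apply \eqref{section} and (i). For the last claim, precompose $f$ with a map $U'\to U$ that sends each natural edge over boundedly many natural edges.

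(iii) Translates of $p$ and $q$ cut a natural edge into at most three pieces, and each piece lies in a translate of $[p,q]$. Now apply (i).
\end{proof}

It follows that $\Lambda(\phi R_0,R_0)$ is comparable to the minimum of $\max_i\|\Phi(s_i)\|$ over the automorphisms $\Phi$ representing $\phi$.

\subsection{Surgery paths}\label{Sec:surgery}

The constructions below depend on a basis $s_1,\dots,s_{n-1},t$, which may be any basis of $\F$. Set
\[
A=\langle s_1,\dots,s_{n-1}\rangle,\qquad u=s_1^2\cdots s_{n-1}^2,
\]
and let $S$ be the non-separating sphere with vertex group $A$. For $T\in\cK$, let $\ell_T$ be the axis of $u$, and let $c(T)$ be the minimum of $c_T(p,up)$ over natural vertices $p\in\ell_T$.

A \emph{marker} is a point $\xi\in\partial\F\smallsetminus\{u^{\pm\infty}\}$. We write $\xi_X$ for $(u^{-\infty},u^{\infty},\xi)_X$. The points $\xi_T$ are exactly the natural vertices on $\ell_T$. By \eqref{section}, $c(T')\le c(T)+2d(T,T')$.

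\begin{lemma}\label{fill}
The only non-separating sphere in which $u$ is elliptic is $S$. If $u$ is elliptic in any sphere of $T\in\cK$, then $T\in\St(S)$.
\end{lemma}

\begin{proof}
It is standard, from Whitehead's criterion, that $u$ lies in no proper free factor of $A$. A vertex group containing $u$ meets $A$ in a free factor of $A$, so it contains $A$. Being a proper free factor of $\F$, it equals $A$. This gives the first claim. In the situation of the second, $T/\F$ has a connected subgraph with fundamental group $A$. Enlarge it, without changing its fundamental group, until it contains all vertices. Exactly one edge is left over, and its sphere is $S$.
\end{proof}

\begin{proposition}\label{surgery}
Let $\cT\subset\cK$ be finite. There is $N$ and, for every splitting $X$, a sequence of splittings and surjective simplicial maps
\[
\sigma_0X\to\sigma_1X\to\dots\to\sigma_NX\to X
\]
with the following properties.
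\begin{enumerate}[(i)]
\item If $X'$ is a collapse of $X$, its sequence is obtained from that of $X$ by collapsing the edges that lie over collapsed edges. Thus each $\sigma_i$ is $1$--Lipschitz on $\cS$ and on $\cK$.
\item For $T\in\cT$ we have $\sigma_NT=T$ and $d(\sigma_0T,\St(S))\le1$. Each map $\sigma_iT\to\sigma_{i+1}T$ is an isomorphism or folds one orbit of pairs of edges, and these maps form a fold path.
\item For $T\in\cK$, the axis of $u$ in $\sigma_iT$ maps isomorphically onto $\ell_T$. The lifts $\tilde p,\tilde q$ of $p,q\in\ell_T$ satisfy $c_{\sigma_iT}(\tilde p,\tilde q)\prec c_T(p,q)$. If $T$ collapses to $X$, the image $\tilde\xi_X\in\sigma_iX$ of $\tilde\xi_T$ does not depend on $T$.
\item Each $\sigma_i$ fixes the rose of the chosen basis.
\end{enumerate}
\end{proposition}

For $T\in\cT$ we call $(\sigma_iT)$ a \emph{surgery path of $T$}. Consecutive terms are at distance at most $2$ in $\cK$, since the half-folded tree collapses to both.

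\begin{proof}
Let $v\in S$ be the vertex fixed by $A$, so that $[v,tv]$ is an edge. Give $X$ its natural simplicial structure and the root $o_X=(tu^\infty)_X$. For a subtree $D\ni o_X$, take a copy $\{w\}\times X$ for each vertex $w$ of $S$, and identify
\[
(gv,gx)\sim(gtv,gx)\qquad\text{for }g\in\F,\ x\in D .
\]
We are gluing trees along non-empty subtrees in the pattern of a tree, so the result is a tree in which each copy embeds. It carries the diagonal action and maps simplicially to $X$. Let $X_D$ be its minimal subtree. The construction commutes with collapses, provided $D$ is replaced by its image.

Let $T\in\cK$ and $o=o_T$. The tree $T_{\{o\}}$ is the union of the translates of the convex hull of $Ao\cup At^{-1}o$ in $\{v\}\times T$. Replacing the gluing points by edges gives a tree in $\St(S)$ that collapses to $T_{\{o\}}$.

Every edge of $T_{\{o\}}$ lies on a line that embeds in $T$. This is clear for edges of $T|A$. Up to translation, the other edges lie on the arc from $t^{-1}o$ to $T|A$. For these, join the ray from $t^{-1}o$ to $u^\infty$ in $\{v\}\times T$ to the ray from $t^{-1}o$ to $t^{-1}u^\infty$ in $\{t^{-1}v\}\times T$. This line embeds in $T$ by the choice of $o$. So the image of $T_{\{o\}}$ in the tree glued along any $D$ is cocompact and has no leaves, and it therefore equals $T_D$. Hence the maps $T_D\to T_{D'}$, for $D\subset D'$, are onto, and $T_D$ is also covered by lines that embed in $T$.

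Adding one edge to $D$ identifies one orbit of pairs of adjacent edges. On minimal subtrees this is a single fold or an isomorphism. Each fold lowers the number of orbits of edges, so $T_D$ stabilizes as $D$ exhausts $T$ by finite subtrees. Two points with the same image in $T$ are eventually identified, so $T_D=T$ for some finite $D$.

Choose such a $D$ for each $T\in\cT$. For an edge $e$ of a splitting, let $H(e)$ be its half-space on the side away from the root. List the sets $H(e)$ for the edges of the chosen subtrees. Add all sets $H(e')$, with $e'$ an edge of a member of $\cT$, that contain a listed set. The list is finite, because such an $e'$ separates the root from the median of any three points of the smaller set. Order the list as $H_1,\dots,H_N$, with each set preceding its proper subsets.

For any splitting $X$, let $D_i(X)$ be the subtree formed by $o_X$ and the edges $e$ such that $H(e)\supset H_j$ for some $j\le i$. Put $\sigma_iX=X_{D_i(X)}$. These subtrees are compatible with collapses, which gives (i). For $T\in\cT$ they grow by at most one edge at a time, which gives (ii).

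For (iii), the lift of $p$ is $(v,p)$. As in Lemma~\ref{cost}(i), the cost $c_T(p,q)$ is realized by a path whose base points lie on the axes of $u$. Applying $\sigma_i$ and lifting the base points gives a sequence with bounded steps. For (iv), if $T$ is the rose of the basis, then $o=1$ and $T_{\{o\}}$ has $n$ orbits of edges, so $T_{\{o\}}\to T$ is an isomorphism.
\end{proof}

\begin{corollary}\label{ball}
Let $U,T\in\cK$, and let $z$ lie on a geodesic of $\cS$ from $U$ to $T$. There is $W\in\cK$ with $\dS(W,z)\prec1$ and $d(U,W)\le d(U,T)+2$.
\end{corollary}

\begin{proof}
Use the basis of a rose $R$ with $d(R,U)\le1$. Then $d(R,\sigma_iT)\le d(R,T)$ for all $i$, and the surgery path of $T$ passes near $z$ by Theorem~\ref{known}(i).
\end{proof}

\subsection{Two-coloured sequences}

Suppose that the edges of a splitting are invariantly coloured red and blue, and that both colours occur. A \emph{red component} is a component of the union of the closed red edges.

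\begin{lemma}\label{colour}
Let $Y_a\to\dots\to Y_b$ be surjective, colour preserving, simplicial maps of splittings. Suppose that $Y_a$ has at most $k$ orbits of red components. Then $\{a,\dots,b\}$ can be partitioned into at most $k(n+1)$ intervals, within each of which the induced maps between the sets of red components are injective. Moreover, $\{Y_a,\dots,Y_b\}$ has diameter $\prec k$ in $\cS$, provided that consecutive terms are at bounded distance.
\end{lemma}

\begin{proof}
At a step that is not injective, either two orbits of red components merge or the stabilizer of a component grows. These stabilizers are free factors. So the first event occurs at most $k-1$ times and the second at most $kn$ times.

Let $i\le j$ lie in one interval. Replace each red component of $Y_i$ by its image, which is a whole red component of $Y_j$. In the resulting splitting, collapsing red gives a collapse of $Y_i$, and collapsing blue gives a collapse of $Y_j$. Hence $\dS(Y_i,Y_j)\le4$.
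\end{proof}

\section{Length estimate}\label{Sec:length}

In this section we prove the following geometric form of Theorem~\ref{C}.

\begin{theorem}\label{length}
For all $U,T\in\cK$, we have $d(U,T)\prec\Lambda(U,T)$.
\end{theorem}

Let us first check that this implies Theorem~\ref{C} in the same rank. Put $b=\max_i\|\Phi(s_i)\|$. By Theorem~\ref{length}, we can write $\Phi(x)=\Psi(hxh^{-1})$ with $\|\Psi\|\prec b$. Then $\|hs_ih^{-1}\|\le b+2\|\Psi\|$. For $i=1$ or $i=2$, the word $h$ is a prefix of the reduced form of $hs_ih^{-1}$. So $\|h\|\prec b$, and hence $\|\Phi\|\prec b$.

We prove Theorem~\ref{length} by induction on $n$. For the rest of the section we assume the upper bound of Theorem~\ref{C} in all smaller ranks. It is trivial in rank one.

\subsection{Trees with a common sphere}

\begin{lemma}\label{common}
If $U,T\in\cK$ have a common sphere, then $d(U,T)\prec\Lambda(U,T)$.
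\end{lemma}

\begin{proof}
Put $b=\Lambda(U,T)$. By cocompactness and Lemma~\ref{cost}(ii), we may assume that $T=R_0$ and $U=\Phi R_0$, where one of the following holds.
\begin{enumerate}[(a)]
\item $\Phi$ preserves both factors of a decomposition $\F=B*B'$ given by a partition of the standard basis.
\item $\Phi$ preserves $B=\langle s_1,\dots,s_{n-1}\rangle$, and $\Phi(s_n)=gs_nh$ with $g,h\in B$.
\end{enumerate}
There is $k\in\F$ with $\|k\Phi(s_i)k^{-1}\|\prec b$ for all $i$. We may assume that $k$ does not end with a letter of $B$: in case (a) exchange the factors, and in case (b) compose $\Phi$ with conjugation by an element of $B$. Then $k$ is a prefix of $k\Phi(s_i)k^{-1}$ for $s_i\in B$. So $\|k\|\prec b$, and $\|\Phi(s_i)\|\prec b$ for all $i$. In case (b) it follows that $\|g\|,\|h\|\prec b$.

Suppose that $B$ has rank at least two, and write $\|\cdot\|_B$ for length in $\Aut(B)$. Sending $(T,p)$ to $T|B$ together with the projection of $p$ is a coarsely Lipschitz map between the graphs of pointed trees. Hence $\|x\|_B\prec\|x\|$ for $x\in B$. By induction, $\Phi|_B$ has length $\prec b$. This also holds in rank one, and the same argument applies to $B'$. Case (a) follows.

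In case (b) it remains to bound the length of $s_n\mapsto s_nh$, the left transvection being symmetric. If $n=2$, then $h=s_1^j$, and $|j|\prec\|h\|$ because infinite cyclic subgroups of $\Aut(\F)$ are undistorted \cite{Al}.

If $n\ge3$, choose a sequence of $m\prec b$ Nielsen moves through bases $\beta_0,\dots,\beta_m$ of $B$, from $(s_i)$ to $(hs_ih^{-1})$. Fix a triple in $\partial B$ whose median in the Cayley tree of $\beta_0$ is $1$, and let $x_j\in B$ be its median in the Cayley tree of $\beta_j$. Then $x_j^{-1}x_{j+1}$ has bounded length in the basis $\beta_j$. Also $x_m=h^{-1}$, since $x\mapsto xh^{-1}$ is an equivariant isomorphism from the first tree to the last. So the bases $(\beta_j,s_nx_j)$ lead in bounded steps from $(\beta_0,s_n)$ to $(\beta_m,s_nh^{-1})$. Undoing the moves on $B$ leads to $(\beta_0,s_nh^{-1})$, as required.
\end{proof}

\subsection{Trees that are close in the free splitting graph}

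A \emph{chain} is a sequence of trees in $\cK$ in which consecutive terms have a common sphere. Each consecutive pair is a \emph{link}. The \emph{length} of the chain is the sum of the $d$--distances across its links.

The next lemma starts from a sphere that is compatible with two given splittings but may be far away in the word metric. We replace it by a nearby one, in the spirit of Whitehead's algorithm.

\begin{lemma}\label{three}
Let $f\colon U\to T$ be a simplicial map of cost at most $b$ between trees in $\cK$. Let $\Sigma'$ be a collapse of $T$, let $\Sigma$ be obtained from $U$ by collapsing the edges that lie over collapsed edges, and let $\bar f\colon\Sigma\to\Sigma'$ be the induced map. Let $v$ be a vertex of $\Sigma$ and put $v'=\bar f(v)$. Assume that:
\begin{enumerate}[(i)]
\item $v$ and $v'$ have the same stabilizer $B$;
\item $\Sigma'$ is obtained from a splitting $Y$ by collapsing one orbit of edges, and the preimage $P\subset Y$ of $v'$ is not a point;
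\item for each vertex $w\ne v$ with $\bar f(w)=v'$, the images of the edges at $w$ are all attached to $P$ at the same vertex.
\end{enumerate}
Then there is a chain $U,U',T',T$ of length $\prec b$.
\end{lemma}

\begin{proof}
Let $Z\subset T$ be the preimage of $v'$. Each edge of $\Sigma'$ at $v'$ is attached to a vertex of $Z$, which we call its \emph{mark}. It has a mark in $P$ as well. In this proof, $w$ always denotes a vertex as in (iii). Let $U_w\subset U$ be its preimage, and let $H_w\subset Z$ be the convex hull of the marks of the images of the edges at $w$.

The stabilizer of $w$ lies in $B$, so it fixes $[v,w]$ and is trivial. Thus $U_w$ is disjoint from its translates and contains boundedly many natural vertices. Since $H_w\subset f(U_w)$,
\begin{equation}\label{Hw}
H_w\text{ has $c_T$--diameter}\prec b .
\end{equation}

\emph{Step 1: unfolding $Z$.} Choose $B$--equivariantly a vertex $a(e)\in Z$ for each edge $e$ of $P$. Replace each vertex $x$ of $P$ by a copy of the convex hull in $Z$ of the marks located at $x$ and of the points $a(e)$ with $x\in e$. Attach each $e$ at the two copies of $a(e)$. The result is a marked $B$--tree $Z_0$. It is the convex hull of its marks, because $Y$ is minimal. It maps to $Z$, respecting marks.

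Let $Z_1$ be obtained by collapsing the edges of $P$. For $i\ge1$, as long as $Z_i\to Z$ is not injective, fold one orbit of pairs of edges with the same image, and let $Z_{i+1}$ be the convex hull of the marks in the folded tree. This process ends with $Z$.

Define $H_w^i\subset Z_i$ in the same way as $H_w$. By (iii), $H_w^0$ maps isomorphically to $H_w$, and hence so does each $H_w^i$. Call an edge of $Z_i$ \emph{unused} if it lies in no $H_w^i$. The edges of $P$ are unused in $Z_0$. Fix the last index $i$ for which $Z_i$ has an unused edge.

Either $Z_i=Z$, or $Z_i$ has at most two orbits of unused edges. Indeed, an unused edge that is neither folded nor collapsed at the next step is the only preimage of its image. That image would separate marks and would be an unused edge of $Z_{i+1}$.

\emph{Step 2: the tree $T'$.} Let $T'\in\cK$ be obtained from $T$ by equivariantly replacing $Z$ with $Z_i$. We claim that the map $T'\to T$ has cost $\prec b$. We may assume $Z_i\ne Z$. The marks fall into boundedly many orbits. Cut a natural edge of $T'$ at the translates of marks and of endpoints of unused edges. This gives boundedly many pieces, each of one of three kinds:
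\begin{itemize}
\item an unused edge, whose image is an edge or a point;
\item a segment outside the translates of $Z_i$, which is a copy of part of a natural edge of $T$;
\item a translate of a segment of $Z_i$ that has no mark or branch point in its interior and shares an edge with some $H_w^i$.
\end{itemize}
A segment of the third kind is contained in that $H_w^i$, because the leaves of $H_w^i$ are marks. So \eqref{Hw} proves the claim. Both $T'$ and $T$ collapse to $\Sigma'$, and Lemma~\ref{common} gives $d(T',T)\prec b$.

\emph{Step 3: the tree $U'$.} Let $V\subset Z_i$ be the convex hull of the marks of the images of the edges at $v$. Using (i), equivariantly replace the preimage of $v$ in $U$ by $V$. This gives $U'\in\cK$. Map $U'$ to $T$ by $Z_i\to Z$ on $V$, and by $f$ outside the translates of $V$.

This map has cost $\prec b$. To see this, cut a natural edge of $U'$ at the translates of the attaching points of $V$. A piece outside the translates of $V$ is part of a natural edge of $U$. A piece in $V$ is a segment of $T'$ whose interior is disjoint from its translates, so it meets boundedly many natural edges of $T'$ and Step 2 applies. By Lemma~\ref{cost}(ii), $\Lambda(U',T')\prec b$.

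Now define a map $U'\to T'$. On $V$ use the inclusion into $Z_i$. On $U_w$ use $f$, followed by projection to $H_w$, followed by the lift to $H_w^i$. Extend equivariantly, and use $f$ everywhere else. This map is onto, because $T'$ is minimal. The only preimage of the interior of an unused edge is its copy in $V$. These two edges therefore define the same partition of $\partial\F$. So $U'$ and $T'$ have a common sphere, and $d(U',T')\prec b$ by Lemma~\ref{common}.

Finally, $U$ and $U'$ both collapse to $\Sigma$, and $\Lambda(U,U')\prec b+d(T,U')\prec b$. Hence $d(U,U')\prec b$.
\end{proof}

We now return to the notation of Section~\ref{Sec:surgery}.

\begin{proposition}\label{near}
If $T\in\cK$ and $\dS(T,S)\le r$, there is a chain from $T$ to a tree in $\St(S)$ with $\prec_r1$ links and length $\prec_r c(T)$.
\end{proposition}

\begin{proof}
There are spheres $S=X_0,\dots,X_r$, with consecutive terms compatible, such that $X_r$ is a sphere of $T$. We induct on the length of such a sequence. The case $r=0$ is trivial, and we may assume $X_{r-1}\ne X_r$. Let $\cT$ consist of $T$ and, for each $j$, a tree in $\cK$ having both $X_{j-1}$ and $X_j$ as spheres. Apply Proposition~\ref{surgery}.

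Collapse the tree chosen for $j=r$ to a splitting $Y$ whose spheres are $X_{r-1}$ and $X_r$. Colour these red and blue, respectively, and pull the colours back to each $\sigma_iY$. Let $a$ be the largest index for which at least one of the following holds:
\begin{enumerate}[(1)]
\item $a=0$;
\item $\sigma_aT\in\St(S)$;
\item some natural edge of $\sigma_aY$ contains both colours.
\end{enumerate}

Let $a<i\le j\le N$. By Lemma~\ref{fill}, translates of the axis of $u$ cover $\sigma_iT$. By Lemma~\ref{cost}(iii) and Proposition~\ref{surgery}(iii), the map $\sigma_iT\to\sigma_jT$ has cost $\prec c(T)$. Since (3) fails at $i$, the tree $\sigma_iY$ has at most $3n-3$ orbits of red components. Partition $\{a+1,\dots,N\}$ into boundedly many intervals by Lemma~\ref{colour}.

For each interval $[i,j]$, we apply Lemma~\ref{three} to $\sigma_iT\to\sigma_jT$, with $\Sigma=\sigma_iX_r$ and $\Sigma'=\sigma_jX_r$. Let $v$ be the image of a red component of $\sigma_iY$. Injectivity on the set of red components gives hypothesis (i). For (ii), collapse all red edges of $\sigma_jY$ except for one orbit that meets the red component over $v'$. Any other vertex $w$ over $v'$ comes from a single vertex of $\sigma_iY$, again by injectivity, and this gives (iii).

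Adjacent trees in $\cK$ have a common sphere, so each remaining single fold contributes at most two links. We obtain a chain from $T$ to $\sigma_aT$ with boundedly many links and length $\prec c(T)$.

In cases (1) and (2), at most one more link finishes the proof. In case (3), the splittings $\sigma_aX_{r-1}$ and $\sigma_aX_r$ share a sphere $X'_{r-1}$, which is a sphere of $\sigma_aT$. Choose any sphere $X'_j$ of $\sigma_aX_j$ for $j<r-1$. Consecutive terms are compatible, and $X_0'=S$ by Proposition~\ref{surgery}(i) and (iv). Since $c(\sigma_aT)\prec c(T)$, induction applies.
\end{proof}

\begin{corollary}\label{chain}
If $U,T\in\cK$ and $\dS(U,T)\le r$, there is a chain from $T$ to $U$ with $\prec_r1$ links and length $\prec_r\Lambda(U,T)$.
\end{corollary}

\begin{proof}
Use the basis of a rose $R$ with $d(R,U)\le1$. The word $u$ has bounded length in this basis, so Lemma~\ref{cost} gives $c(T)\prec\Lambda(U,T)$. Proposition~\ref{near} gives a chain from $T$ to some $T'\in\St(S)$. Then $\Lambda(R,T')\prec_r\Lambda(U,T)$, and Lemma~\ref{common} bounds $d(R,T')$. Append $R$ and $U$ to the chain.
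\end{proof}

\subsection{Trees that are far apart}

To remove the bound on $\dS$, we repeatedly halve a path in $\cK^\bullet$ along which the base point crosses $u^5$. We show that one of the two halves always detects all but a bounded part of what the whole path detects along the geodesic from $S$ to $T$. The next definition makes this precise.

\begin{definition}
A pair of markers $(\xi,\eta)$ is \emph{short} in $T\in\cK$ if there are markers $\xi=\xi^0,\xi^1,\dots,\xi^5=\eta$ such that, for each $k$, some orbit of natural edges does not occur in $[\xi^{k-1}_T,\xi^k_T]$.
\end{definition}

\begin{lemma}\label{lift}
Let $W$ lie on a surgery path of $T$. If the translates of $[\tilde\xi_T,\tilde\eta_T]$ do not cover $W$, then $(\xi,\eta)$ is short in $W$.
\end{lemma}

\begin{proof}
Under a single fold of edges, the image of a line lies within distance one of the line with the same ends. So each fold moves the median defined by $\xi$ at most one edge along the axis. The number of folds from $W$ to $T$ is less than the number of orbits of edges in $W$. Hence $[\xi_W,\tilde\xi_T]$ omits an orbit of edges. So does $[\tilde\eta_T,\eta_W]$, and so does $[\tilde\xi_T,\tilde\eta_T]$ by assumption.

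Shrink each of these three segments to its largest subsegment with natural endpoints, discarding the middle one if it contains no natural vertex. There are at most two gaps, and each is a single natural edge. This gives at most five segments, each of which omits an orbit of natural edges.
\end{proof}

\begin{lemma}\label{merge}
For every $r$ there is $\Delta_0(r)$ with the following property. Suppose that $(\xi,\zeta)$ is short in $T$, that $(\zeta,\eta)$ is short in $T'$, and that $\dS(T,T')\le r$. Then $T$ has a surgery path such that $(\xi,\eta)$ is short in every term $W$ with $\dS(W,T)\ge\Delta_0(r)$.
\end{lemma}

\begin{proof}
The hypotheses give markers $\xi=\xi^0,\dots,\xi^{10}=\eta$. Say that an orbit of edges of $\sigma_iX$ \emph{misses} $k$ if it does not occur in $[\tilde\xi^{k-1}_X,\tilde\xi^k_X]$. All orbits lying over it, at smaller indices $i$, then miss $k$ too. We use the same term for $X$ itself. Each $k\in\{1,\dots,10\}$ is missed by a sphere of $T$ or of $T'$.

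Choose spheres $X_1,\dots,X_h$, with $h\prec_r1$, that include these ten spheres and end with a sphere of $T$. Choose them so that consecutive terms are distinct spheres of a common tree $Z_j\in\cK$. Apply Proposition~\ref{surgery} to $\{T,Z_1,\dots,Z_{h-1}\}$. We construct indices $N=i_1\ge\dots\ge i_h$ with $\dS(\sigma_{i_j}T,T)\prec_r1$ and with the following property: either $i_j=0$, or some orbit $E_j$ of edges of $\sigma_{i_j}X_j$ misses every $k$ that is missed by one of $X_1,\dots,X_j$.

Suppose that $i_j>0$ and $E_j$ are given. In $\sigma_{i_j}Z_j$, colour $E_j$ red, colour the edges over $X_{j+1}$ blue, and collapse the rest. Pulling back gives two-coloured collapses $Y_i$ of $\sigma_iZ_j$ for $i\le i_j$. Let $i_{j+1}$ be the largest such $i$ for which $Y_i$ has more than $2n+9$ orbits of red components, or $0$ if there is none. We have $\dS(Y_i,\sigma_iT)\prec_r1$ because $\sigma_i$ is Lipschitz. So Lemma~\ref{colour} gives the distance bound.

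If $i_{j+1}>0$, some red component of $Y_{i_{j+1}}$ contains no natural vertex and no translate of the eleven lifted markers. It is an arc inside a natural edge. At one of its endpoints a red edge meets a blue edge, and the orbits of these two edges miss the same values of $k$. Take the blue orbit as $E_{j+1}$. This completes the construction.

If $i_h>0$, then $[\tilde\xi_T,\tilde\eta_T]$ omits an orbit of edges of $\sigma_iT$ for every $i\le i_h$, and Lemma~\ref{lift} applies. In any case, the terms with $i\ge i_h$ stay within distance $\prec_r1$ of $T$, by Theorem~\ref{known}(i).
\end{proof}

Write $(Z|T)_S$ for the Gromov product in $\cS$ based at $S$. By Theorem~\ref{known}(i), there is $\rho$ with the following property. If $\gamma$ is a geodesic from $S$ to $T$, parametrized by arc length, then every surgery path of $Z\in\cK$ passes within $\rho$ of each point $\gamma(s)$ with $s\le(Z|T)_S$. Fix an integer $\Delta\ge\Delta_0(2\rho)+2\rho+2$.

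\begin{proposition}\label{descent}
Let $(T_j,p_j)$, $0\le j\le m$, be a path in $\cK^\bullet$ from $(T,p)$ to $(T,u^5p)$, and let $\gamma$ be a geodesic from $S$ to $T$. There are an index $j$, an integer $0\le r\le\log_2m+2$, and pairs of markers $(\xi^i,\eta^i)$, $1\le i\le r$, such that:
\begin{enumerate}[(i)]
\item $r\Delta\le\dS(S,T)$ and $(T_j|T)_S\le(r+1)\Delta$;
\item $(\xi^i,\eta^i)$ is not short in any tree of $\cK$ within $\dS$--distance $\rho$ of $\gamma(i\Delta)$;
\item $c_{T_j}(\xi^i_{T_j},\eta^i_{T_j})\prec m/2^i$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $\dS(S,T)<\Delta$, take $r=0$. Otherwise, project the base points to the axes of $u$. Choose markers $\zeta^j$ so that $\zeta^j_{T_j}$ is $p_j$ if $p_j$ is a vertex, and is the initial vertex of $p_j$ along the axis if $p_j$ is an edge. We can take $\zeta^m=u^5\zeta^0$. To an interval $J=[a,b]$ we associate the pair $(\zeta^a,\zeta^b)$. If $b=a+1$, its two medians are equal or adjacent in $T_a$ or in $T_b$, so the pair is short in that tree.

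We construct intervals $[0,m]=J_1\supset J_2\supset\cdots$ whose pairs $(\xi^i,\eta^i)$ satisfy (ii). If the pair of $J_1$ is short in $W$, one of its five segments contains a full period of $u$. Then $W\in\St(S)$ by Lemma~\ref{fill}. Since $\Delta-\rho>1$, this proves (ii) for $i=1$.

Suppose that $|J_i|\ge2$ and $(i+1)\Delta\le\dS(S,T)$. Cut $J_i$ into two halves, as equally as possible. Assume that the pairs of both halves are short in trees $Z$ and $Z'$ within $\rho$ of $\gamma((i+1)\Delta)$. The surgery path of $Z$ given by Lemma~\ref{merge} has a term within $\rho$ of $\gamma(i\Delta)$. This term is at distance at least $\Delta-2\rho$ from $Z$, so the pair of $J_i$ is short in it. This is a contradiction, so one of the halves can serve as $J_{i+1}$.

The process stops at some $r\le\log_2m+2$. If $(r+1)\Delta>\dS(S,T)$, any $j\in J_r$ satisfies (i). Otherwise $|J_r|=1$, and we choose $j\in J_r$ so that the pair of $J_r$ is short in $T_j$. Apply Lemma~\ref{merge} to this pair and a degenerate pair, both in $T_j$. If $(T_j|T)_S>(r+1)\Delta$, the resulting surgery path contradicts (ii) at $\gamma(r\Delta)$. This proves (i).

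For (iii), let $J_i=[a,b]$. Follow the median of $\zeta^a$ from $T_j$ to $T_a$, then the given path to $T_b$, then the median of $\zeta^b$ back to $T_j$. By \eqref{section}, this takes at most $2|J_i|+2$ steps.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{length}]
As in the proof of Corollary~\ref{chain}, it suffices to show that $d(T,\St(S))\prec c(T)$. Apply Proposition~\ref{descent} to a path of length $m\le5c(T)$, and put $s=(T_j|T)_S$. The point $\gamma(s)$ is uniformly close to a geodesic from $T$ to $T_j$. By Corollary~\ref{ball}, there is $W\in\cK$ with $\dS(W,\gamma(s))\prec1$ and $d(T,W)\le m+2$. If $s<\Delta$, Proposition~\ref{near} applied to $W$ finishes the proof.

Otherwise, let $k\le r$ be largest with $k\Delta\le s$. Then $k\ge1$ and $s\le(k+1)\Delta$. On one surgery path of $T_j$, choose terms $W_i$ within $\rho$ of $\gamma(i\Delta)$, for $1\le i\le k$. By Lemma~\ref{lift}, the translates of the lift of $[\xi^i_{T_j},\eta^i_{T_j}]$ cover $W_i$. By Lemma~\ref{cost}(iii) and Proposition~\ref{surgery}(iii), the map from $W_i$ to any later term of the path has cost $\prec m/2^i$.

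One of $W_i$ and $W_{i+1}$ maps to the other, and they are at bounded distance in $\cS$. So Corollary~\ref{chain} gives $d(W_i,W_{i+1})\prec m/2^i$. Also $\Lambda(W_k,W)\prec\Lambda(W_k,T_j)+d(T_j,W)\prec m$ and $\dS(W_k,W)\prec1$, so $d(W_k,W)\prec m$. Summing, and using $k\le\log_2m+2$, we get $d(T,W_1)\prec m$. Therefore $c(W_1)\prec m$. Since $\dS(W_1,S)\le\Delta+\rho$, Proposition~\ref{near} gives $d(W_1,\St(S))\prec m$.
\end{proof}

This completes the induction. All results of this section, and Theorem~\ref{C}, now hold in every rank.

\section{Quasi-geodesics in $\Out(\F)$}\label{Sec:quasi}

In this section $n\ge3$. The orbit map $\Out(\F)\to\cK$ is a quasi-isometry. So, by Theorem~\ref{known}(ii), Theorem~\ref{A} follows from the next statement.

\begin{theorem}\label{main}
Any two distinct roses $x,y$ are joined by a uniform quasi-geodesic of $\cK$ that is a uniform reparametrized quasi-geodesic in $\cS$.
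\end{theorem}

We first choose widely spaced points near a geodesic of $\cS$. We then interpolate a chain of roses, and finally we join consecutive roses.

\subsection{An efficient chain}

Let $\gamma$ be a geodesic of $\cS$ from $x$ to $y$. Fix $\rho_1$ large in terms of $n$, and $\Delta_1$ large in terms of $\rho_1$. Choose $0=t_0<\dots<t_r=\dS(x,y)$ with gaps between $\Delta_1$ and $2\Delta_1$, taking $r=1$ if $\gamma$ is shorter than $\Delta_1$. Consider sequences $x=w_0,\dots,w_r=y$ in $\cK$ with $\dS(w_l,\gamma(t_l))\le\rho_1$, and choose one that minimizes the sum of the numbers
\[
b_l=d(w_{l-1},w_l)\ge1 .
\]
We call its terms \emph{anchors}.

\begin{lemma}\label{anchor}
For $i<j$, we have $b_{i+1}+\dots+b_j\le7\,d(w_i,w_j)$.
\end{lemma}

\begin{proof}
Take a geodesic of $\cK$ from $w_i$ to $w_j$. Its nearest point projection to $\gamma$ in $\cS$ moves in bounded steps. For $i\le l<j$, let $z_l$ be its first vertex that projects to $\gamma((t_l+t_{l+1})/2)$ or beyond. These vertices are distinct and occur in order.

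For $i<l<j$, hyperbolicity implies that a geodesic of $\cS$ from $z_{l-1}$ to $z_l$ passes uniformly close to $\gamma(t_l)$. Corollary~\ref{ball} gives $w_l'\in\cK$ with $\dS(w'_l,\gamma(t_l))\le\rho_1$ and $d(z_{l-1},w'_l)\le3d(z_{l-1},z_l)$. The sum of the distances along $w_i,w'_{i+1},\dots,w'_{j-1},w_j$ is then at most $7d(w_i,w_j)$. The lemma follows by minimality.
\end{proof}

\begin{proposition}\label{corners}
There are distinct roses $x=Q_0,\dots,Q_k=y$ and distinct spheres $X_1,\dots,X_k$, with $X_i$ common to $Q_{i-1}$ and $Q_i$, such that for all $i<j$,
\begin{equation}\label{discrete}
j-i\prec\dS(Q_i,Q_j)\qquad\text{and}\qquad\sum_{l=i+1}^jd(Q_{l-1},Q_l)\prec d(Q_i,Q_j).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: a chain of roses.} By Corollary~\ref{chain} and Lemma~\ref{cost}(ii), $w_{l-1}$ and $w_l$ are joined by a chain with boundedly many links and length $\prec b_l$. Replace each tree by a rose to which it collapses.

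Consider a link, with roses $\psi R_0$ and $\psi'R_0$. Up to bounded factors on both sides, $\psi^{-1}\psi'$ has the form (a) or (b) from the proof of Lemma~\ref{common}. An element of the form (b) fixes a sphere of $R_0$. By Theorem~\ref{known}(iii), an element of the form (a) is a product of two elements of length $\prec b_l$, each supported on one factor. Each of these fixes a sphere of $R_0$. So does each transvection, inversion and transposition, since $n\ge3$.

We can therefore interpolate to get a chain of roses $x=P_0,\dots,P_k=y$. Its links are grouped into $r$ consecutive blocks of bounded size, and the roses of block $l$ are within distance $\prec b_l$ of $w_{l-1}$ and $w_l$. The first inequality of \eqref{discrete} holds for this chain.

\emph{Step 2: separating the roses.} For $0<i<k$, assign $i$ to the block $l$ containing the link $(P_{i-1},P_i)$, and put $\beta_i=b_l$. Put $\beta_0=\beta_k=0$, $Q_0=x$ and $Q_k=y$. Choose a common sphere for each link.

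Let $0<i<k$. Pick a basis element $a$ of $P_i$ whose sphere is neither of those chosen for the two links at $P_i$, and pick two other basis elements $s,s'$. The automorphisms $s\mapsto sa^p$, $s'\mapsto s'a^q$ form a subgroup $\mathbb Z^2<\Out(\F)$. It lies in the stabilizer of the splitting obtained by collapsing the $a$--edges, which is virtually abelian and undistorted. So the orbit $\mathcal O_i$ of $P_i$ is a uniformly quasi-isometrically embedded copy of $\mathbb Z^2$. All its roses have both of the chosen spheres.

Let $M$ be a large constant. In order of decreasing $\beta_i$, we choose $Q_i\in\mathcal O_i$ so that $d(P_i,Q_i)\le M\beta_i$, and so that $Q_i$ is at distance at least $\beta_i$ from every anchor and from every $Q_j$ chosen earlier. To see that this is possible, we count the obstacles within $(M+1)\beta_i$ of $P_i$.

By Lemma~\ref{anchor}, the anchors there are covered by $O(M)$ balls of radius $\beta_i$. An earlier $Q_j$ there has $\beta_i\le\beta_j=O(M\beta_i)$, since it is at distance at least $\beta_j$ from the anchors of the block of $i$. If $2^e\beta_i\le\beta_j<2^{e+1}\beta_i$, both anchors of the block of $j$ are within $O(M2^e\beta_i)$ of $P_i$. By Lemma~\ref{anchor}, there are $O(M)$ such $j$ for each $e$. So the obstacles exclude $O(\beta_i^2M\log M)$ points of $\mathcal O_i$. The number of available points is at least a fixed multiple of $M^2\beta_i^2$. We fix $M$ large enough that a choice always exists.

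If $i\ne j$ and $\beta_i\le\beta_j$, then $d(Q_i,Q_j)\ge\beta_i$. Also $d(Q_i,Q_j)\ge\beta_j-O(\beta_i)$, since $Q_i$ is within $O(\beta_i)$ of an anchor. Hence $\beta_i+\beta_j\prec d(Q_i,Q_j)$.

Now let $i<j$. Let $w$ be the first anchor of the block of $i$, and let $w'$ be the last anchor of the block of $j$, with $w=x$ if $i=0$ and $w'=y$ if $j=k$. The sum in \eqref{discrete} is at most a fixed multiple of the sum of the $b_l$ between $w$ and $w'$. By Lemma~\ref{anchor}, it is therefore
\[
\prec d(w,w')\prec d(Q_i,Q_j)+\beta_i+\beta_j\prec d(Q_i,Q_j).
\]
The first inequality of \eqref{discrete} persists because $\dS(P_i,Q_i)\le2$.

\emph{Step 3: distinct spheres.} If links $i<j$ have the same chosen sphere, delete $Q_i,\dots,Q_{j-1}$. The result is again a chain satisfying \eqref{discrete}, with the same constants. Repeat until the spheres are distinct.
\end{proof}

\subsection{Joining consecutive roses}

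Let $1\ne\alpha\in\F$ and $\xi,\eta\in\partial\F\smallsetminus\{\alpha^{\pm\infty}\}$. For a splitting $X$ in which $\alpha$ is hyperbolic, take the signed distance along the axis of $\alpha$ from the projection of $\eta$ to the projection of $\xi$, and divide by the translation length of $\alpha$. We call the result $\tau(X)$ the \emph{twist coordinate} of $(\alpha,\xi,\eta)$.

A collapse preserves the weak order of the projections of $\xi$ and $\alpha^k\eta$ for every integer $k$. So it changes $\tau$ by at most $1$, as long as $\alpha$ remains hyperbolic. Thus $\tau$ is $1$--Lipschitz on $\cK$, and it varies by at most $2$ on $\St(Y)$ whenever $\alpha$ is hyperbolic in $Y$.

\begin{lemma}\label{link}
Let $R\ne R'$ be roses with a common sphere $X$. There are a uniform quasi-geodesic $\Gamma$ of $\cK$ from $R$ to $R'$, contained in $\St(X)$, and a $1$--Lipschitz function $h\colon\cK\to\mathbb R$, such that:
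\begin{enumerate}[(i)]
\item $h(R)=h(R')=0$, and $h$ varies by at most $2$ on $\St(Y)$ for every non-separating sphere $Y\ne X$;
\item each $T\in\Gamma$ is at most $10h(T)$ steps along $\Gamma$ from an endpoint.
\end{enumerate}
\end{lemma}

\begin{proof}
Write the basis of $R$ as $(s_1,\dots,s_{n-1},t)$, where $X$ has vertex group $A=\langle s_1,\dots,s_{n-1}\rangle$. After a conjugation and possibly an inversion, the basis of $R'$ is $(s'_1,\dots,s'_{n-1},gt)$, where the $s'_i$ form a basis of $A$ and $g\in A$. Put $\alpha=s_1^2\cdots s_{n-1}^2$, and define $\alpha'$ in the same way from the $s_i'$. Consider the automorphisms that fix $A$ pointwise and satisfy
\[
\lambda(t)=\alpha t,\qquad\mu(t)=t\alpha'.
\]
They commute and fix $X$. There is a uniform $\kappa\ge1$ with $d(R,\lambda R)\le\kappa$ and $d(R',\mu R')\le\kappa$.

Choose $\eta\in\partial A$ fixed by neither $\alpha$ nor $\alpha'$. Let $\tau_1$ and $\tau_2$ be the twist coordinates of $(\alpha,t\alpha'^{\,\infty},\eta)$ and $(\alpha',t^{-1}\alpha^{\infty},\eta)$. The point $t\alpha'^{\,\infty}$ is fixed by $\mu$, and $\lambda$ translates it by $\alpha$. The point $t^{-1}\alpha^\infty$ is fixed by $\lambda$, and $\mu$ translates it by $\alpha'^{-1}$. So, after adjusting signs, $\lambda$ adds $(1,0)$ to $(\tau_1,\tau_2)$ and $\mu$ adds $(0,1)$.

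Replacing $(\lambda,\tau_1)$ by $(\lambda^{-1},-\tau_1)$ if necessary, we may assume $\tau_1(R')\le\tau_1(R)$. Likewise, we may assume $\tau_2(R)\le\tau_2(R')$. Set
\[
h(T)=\max\big\{\tau_1(T)-\tau_1(R),\ \tau_2(T)-\tau_2(R')\big\}.
\]
Lemma~\ref{fill} gives (i). For $j\ge0$ we have $h(\lambda^jR)=h(\mu^jR')=j$. Put $D=d(R,R')$. For $i,j\ge0$, the distance from $\lambda^iR$ to $\mu^jR'$ is at least $\max\{i,j\}$ and at least $D-\kappa(i+j)$. Hence
\begin{equation}\label{rays}
d(\lambda^iR,\mu^jR')\ge D/(2\kappa+1).
\end{equation}

Join two vertices of $\St(X)$ by an edge whenever their $d$--distance is at most $\kappa$. Take a path from $R$ to $R'$ in the original graph $\St(X)$, of length $L\prec D$, and put $N=10L$. In the enlarged graph, form the path
\[
\Gamma_0:\quad R\to\lambda^NR\to\lambda^NR'\to\lambda^N\mu^NR'\to\lambda^N\mu^NR\to\mu^NR\to\mu^NR'\to R' .
\]
Its odd-numbered pieces follow orbits of $\lambda$ or $\mu$, and its even-numbered pieces are translates of the chosen path or of its reverse. Its length is at most $5N$, and $h\ge9N/10$ outside its first and last pieces.

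Give weight $1$ to the edges of $\Gamma_0$, and a large uniform weight $M>\kappa$ to all other edges. Let $\Gamma$ be a path of least weight from $R$ to $R'$. Each subpath has length at most $M$ times the distance in $\St(X)$ between its endpoints. So $\Gamma$ is a uniform quasi-geodesic, by Theorem~\ref{known}(iii). It has length at most $5N$, and at most $5N/M$ of its edges are not in $\Gamma_0$.

If $h(T)\ge N/2$, then (ii) is clear. Suppose that $h(T)<N/2$ and that $T\notin\Gamma_0$. Then $T$ lies on a subpath that joins two vertices of $\Gamma_0$ and consists of $e\le5N/M$ edges of weight $M$. For large $M$, both of these vertices have $h<9N/10$, so they lie on the first or last piece. By \eqref{rays}, again for large $M$, they lie on the same piece. Their values of $h$ differ by at most $\kappa e$, so that piece joins them with weight at most $\kappa e<Me$. This contradicts minimality.

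Hence, if $h(T)<N/2$, then $T$ is $\lambda^jR$ or $\mu^jR'$ with $j=h(T)$. By minimality, the part of $\Gamma$ between $T$ and the corresponding endpoint has weight at most $j$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take the roses $Q_i$ and the spheres $X_i$ of Proposition~\ref{corners}. The $X_i$ are non-separating, since they are spheres of roses. Apply Lemma~\ref{link} to each link to get $\Gamma_i$ and $h_i$, and let $\Gamma$ be the concatenation of the $\Gamma_i$. Each $\Gamma_i$ lies within $\dS$--distance $1$ of $X_i$. By \eqref{discrete}, $\Gamma$ is a uniform reparametrized quasi-geodesic in $\cS$.

The steps of $\Gamma$ are bounded in $\cK$. It remains to bound the length of $\Gamma$ between $U\in\Gamma_i$ and $V\in\Gamma_j$ in terms of $d(U,V)$. We may assume $i<j$. By \eqref{discrete},
\[
j-i\prec\dS(U,V)\le d(U,V).
\]
The function $h_i$ vanishes at $Q_i$, and it varies by at most $2$ on each of $\St(X_{i+1}),\dots,\St(X_j)$. So $h_i(V)\le2(j-i)$, and therefore $h_i(U)\prec d(U,V)$. By Lemma~\ref{link}(ii), $U$ is $\prec d(U,V)$ steps from an endpoint $Q_a$ of $\Gamma_i$. In the same way, $V$ is $\prec d(U,V)$ steps from an endpoint $Q_b$ of $\Gamma_j$. By \eqref{discrete}, the length of $\Gamma$ between $Q_a$ and $Q_b$ is $\prec d(Q_a,Q_b)\prec d(U,V)$. Adding these three lengths completes the proof.
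\end{proof}

\section{Shadows in sub-factors}\label{Sec:sub}

We now use Proposition~\ref{descent}, inside a proper factor, to force back-tracking.

\begin{proof}[Proof of Theorem~\ref{B}]
In this proof, constants may depend on $\cA$. Choose a basis of $\cA$, extend it to a basis of $\F$, and let $z$ be one of the added elements. Let $S$ and $u\in\cA$ be the sphere and the word of Section~\ref{Sec:surgery} for the group $\cA$. Let $\psi\in\Aut(\cA)$ be fully irreducible, extended by the identity on the added elements. Put $S_q=\psi^qS$ and $u_q=\psi^q(u)$. Let $\phi_q$ be represented by the automorphism
\[
z\mapsto u_qz
\]
that fixes the other basis elements. Then $\phi_q=\psi^q\phi_0\psi^{-q}$, so $\|\phi_q\|\prec q$. This automorphism fixes $\cA$ pointwise, so $\phi_q$ and the identity have the same shadow $T=R_0|\cA$.

Fix $\eta\in\partial\cA$. Send $U\in\cK$ to the tree $U|\cA$ together with the projection of $z\eta$ to it. This commutes with collapses, so it is a coarsely Lipschitz map to the graph of pointed $\cA$--trees. If it sends $\phi_qR_0$ to $(T,x)$, then it sends $R_0$ to $(T,u_qx)$, because $\phi_q(z\eta)=u_qz\eta$.

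An edge path $p$ of length $m$ from $\mathrm{id}$ to $\phi_q$ therefore gives a path of pointed $\cA$--trees, of length $\prec m$, from $(T,x)$ to $(T,u_qx)$. Concatenate five translates of it, and apply Proposition~\ref{descent} in the group $\cA$, using the $\psi^q$--image of the chosen basis. We obtain a tree $T'$, at bounded distance in $\cS(\cA)$ from the shadow of $p$, with
\[
(T'|T)_{S_q}\prec\log m .
\]
So a geodesic of $\cS(\cA)$ from $T$ to $T'$ passes within distance $\prec\log m$ of $S_q$. By Theorem~\ref{known}(ii), a geodesic of $\cF(\cA)$ from $\pi(T)$ to $\pi(T')$ passes within distance $\prec\log m$ of $\pi(S_q)$. Since $\psi$ acts loxodromically,
\[
q\prec d_{\cF(\cA)}\big(\pi(T),\pi(S_q)\big)\prec d_{\cF(\cA)}\big(\pi(T),\pi(T')\big)+\log m .
\]
This is the required inequality.
\end{proof}

The exponential lower bound for paths with bounded shadow is also sharp. Multiplying $z$ by the letters of $u_q$ one at a time gives a path with bounded shadow whose length is at most exponential in $q$.

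\end{document}
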